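\documentclass[11pt]{article}

\usepackage{mathtools, amssymb, amsmath, amsthm, tikz}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\hypersetup{colorlinks=true, linkcolor=blue, citecolor=blue}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}
\title{Batch codes and locally correctable codes\\ with nearly optimal redundancy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A $k$-batch code stores $n$ information symbols so that any $k$ requests can be answered from disjoint sets of codeword symbols. Li and Wootters proved that a systematic linear $k$-batch code with $k\ge3$ needs redundancy $\Omega(\sqrt{nk})$, and the known constructions exceed this by a polynomial factor at every $k=n^\varepsilon$ with $0<\varepsilon<1$. We close this gap. Over every field of fixed prime characteristic, and for all $k\le n$, we construct systematic linear $k$-batch codes with redundancy $\sqrt{nk}\cdot n^{o(1)}$. The same construction gives locally correctable codes of length $N$ that make $Q$ queries, correct $N/(3Q)$ errors, and have redundancy $N^{1+o(1)}/Q$, for all $Q$ above a subpolynomial threshold. These codes meet the Singleton bound up to a factor $N^{o(1)}$. The main step is to write the generator matrix of a Reed--Muller type code as a sum of $n^{o(1)}$ block diagonal matrices with rank-one blocks. We do this by lifting its entries to a cyclotomic function field and applying the fast multipole method there.
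\end{abstract}

\section{Introduction}

This paper determines, up to subpolynomial factors, the redundancy of systematic linear \emph{batch codes} for every number of requests from $3$ to the message length.

Ishai, Kushilevitz, Ostrovsky and Sahai \cite{IKOS04} proposed batch codes as a way to spread load in a storage system and to amortize private information retrieval. A message of $n$ symbols is encoded as $N$ symbols, one per server. Then $k$ users each ask for a message symbol, possibly the same one, and all of them must be served without contacting any server twice. The price of this guarantee is the \emph{redundancy} $N-n$.

\begin{definition}\label{def:batch}
Let $\F$ be a finite field and let $C:\F^n\to\F^N$ be an injective linear map, sending $x$ to $c$. We call $n$ the \emph{dimension} of $C$, and we call $C$ \emph{systematic} if $c_i=x_i$ for all $i\le n$. A set $R\subseteq[N]$ is a \emph{recovery set} for $i\in[N]$ if there are scalars $(\beta_j)_{j\in R}$ with $c_i=\sum_{j\in R}\beta_jc_j$ for every codeword $c$. A systematic code is a \emph{$k$-batch code} if any $i_1,\dots,i_k\in[n]$, not necessarily distinct, have pairwise disjoint recovery sets $R_1,\dots,R_k$.
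\end{definition}

In the terminology of \cite{IKOS04}, these are primitive multiset batch codes. Let $r(n,k)$ be the least redundancy of a systematic linear $k$-batch code of dimension $n$ over $\F$. Li and Wootters \cite{LW21} proved that
\begin{equation}\label{eq:lw}
r(n,k)=\Omega\big(\sqrt{nk}\big)\qquad\text{for }3\le k\le n.
\end{equation}
The known constructions are far from this bound once $k$ is a power of $n$ (see Figure~\ref{fig:main}). At $k=\sqrt n$, for example, \eqref{eq:lw} gives $n^{3/4}$, while the best construction has redundancy about $n^{0.976}$ \cite{HPPVY21}.

We show that the exponent in \eqref{eq:lw} is correct throughout. In all that follows $p$ is a fixed prime, $\F$ is any finite field of characteristic $p$, such as $\F_2$, and implied constants depend only on $p$. We assume $n\ge4$ and write
\[
\Gamma=2^{\sqrt{\log n\,\log\log n}}=n^{o(1)}.
\]

\begin{theorem}\label{thm:batch}
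For every $1\le k\le n$ there is a systematic linear $k$-batch code over $\F$ of dimension $n$ and redundancy at most $\sqrt{nk}\cdot\Gamma^{O(1)}$. The $k$ requests may even be for arbitrary codeword symbols. In particular, $r(n,\lceil n^\varepsilon\rceil)=n^{(1+\varepsilon)/2+o(1)}$ for every fixed $\varepsilon\in(0,1]$.
\end{theorem}

\begin{figure}[t]
\centering
\begin{tikzpicture}[xscale=8,yscale=9]
\draw[->] (0,.45) -- (1.05,.45) node[right] {$\log_n k$};
\draw[->] (0,.45) -- (0,1.04) node[above] {$\log_n r(n,k)$};
\draw[dotted] (0,1) -- (1,1) -- (1,.45);
\node[left] at (0,.5) {$\frac12$};
\node[left] at (0,1) {$1$};
\node[below] at (.5,.45) {$\frac12$};
\node[below] at (1,.45) {$1$};
\draw[blue,dashed,thick] (0,.5) -- (.27,.905) -- (.41,.963) -- (.63,.995) -- (.75,.9995) -- (1,1);
\draw[red,very thick] (0,.5) -- (1,1);
\node[blue,right] at (.27,.88) {\footnotesize earlier constructions};
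\node[red,right,align=left] at (.5,.68) {\footnotesize lower bound \cite{LW21}\\ \footnotesize and Theorem~\ref{thm:batch}};
\end{tikzpicture}
\caption{The redundancy exponent of systematic linear batch codes. The dashed curve is the best of the upper bounds listed in Section~\ref{ssec:related}. The solid line is the true value.}
\label{fig:main}
\end{figure}

Theorem~\ref{thm:batch} follows from a result about the smooth decoders of Katz and Trevisan \cite{KT00}.

\begin{definition}
A \emph{decoder} for a position $i\in[N]$ is a random recovery set $R$ for $i$. Its \emph{load} is $\max_{j\in[N]}\Pr[j\in R]$. A code \emph{has load $1/K$} if every $i\in[N]$ has a decoder of load at most $1/K$.
\end{definition}

If two codewords differ at $i$, then they differ somewhere in every recovery set for $i$. So a code with load $1/K$ has distance at least $K$, and by the Singleton bound it has redundancy at least $K-1$. This argument applies equally to nonlinear codes. Our main theorem says that it is nearly tight for every $K$.

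\begin{theorem}\label{thm:main}
For every integer $K\ge1$ there is a systematic linear code over $\F$ with dimension $n$, load $1/K$, and redundancy at most $K\cdot\Gamma^{O(1)}$.
\end{theorem}

A code is \emph{locally correctable with $Q$ queries from $e$ errors} if, given a word within distance $e$ of a codeword $c$, any chosen $c_i$ can be found with probability at least $2/3$ by reading at most $Q$ symbols.

\begin{corollary}\label{cor:lcc}
There is a constant $A$ such that, whenever $\Gamma^A\le Q\le n$, there is a systematic linear code over $\F$ of dimension $n$ and length $N\le n+\Gamma^A\, n/Q$ that is locally correctable with $Q$ queries from $N/(3Q)$ errors.
\end{corollary}

Thus $N^\eta$ queries can be had with redundancy $N^{1-\eta+o(1)}$, for every fixed $0<\eta<1$. This exponent is optimal for two separate reasons. Any code that corrects $N/(3Q)$ errors has redundancy at least $2\lfloor N/(3Q)\rfloor$, whether or not it is local. Also, any linear code in which each symbol is a combination of at most $Q$ others has redundancy at least $n/Q$ \cite{GHSY12}.

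\begin{remark}[Scope]
Theorem~\ref{thm:main} and Corollary~\ref{cor:lcc} are nearly optimal among all codes. For Theorem~\ref{thm:batch} we claim this only among systematic linear codes, which is the setting of \eqref{eq:lw}. Because of the factor $\Gamma^{O(1)}$, we do not improve the known bounds for constant $k$, and we do not obtain high rate when $k$ is within a factor $\Gamma$ of $n$.
\end{remark}

\subsection{Related work}\label{ssec:related}

\paragraph{Earlier bounds for batch codes.}
The lower bound $\Omega(\sqrt n)$ for $k\ge3$ is due to \cite{RV16,Woo16}, and a second proof of \eqref{eq:lw} appears in \cite{AG21}. Following the constructions of \cite{IKOS04,RSDG16,AY19}, the strongest upper bounds we know of are these.
\begin{itemize}
\item Redundancy $\tilde O(\sqrt n)$ for constant $k$ \cite{VY16}.
\item Redundancy $\tilde O(k^{3/2}\sqrt n)$ for $k<n^{1/3}$ \cite{PV19}.
\item Redundancy $\tilde O(k^{2-\log 3}\,n^{(\log 3)/2})$ for $k<n^{1/2}$ \cite{PPV20}.
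\item Redundancy $O(n^{\delta(\varepsilon)})$ with some $\delta(\varepsilon)<1$ for $k=n^\varepsilon$ and every $\varepsilon<1$, from lifted Reed--Solomon codes \cite{HPPVY21}.
\end{itemize}
The greedy passage from smooth decoders to batch codes that we use goes back to \cite{IKOS04}.

\paragraph{Other kinds of locality.}
Locally correctable codes with rate near $1$ and $N^\eta$ queries were constructed in \cite{KSY14,GKS13,HOW15}. Kopparty, Meir, Ron-Zewi and Saraf \cite{KMRS17} reduced the number of queries to $\Gamma^{O(1)}$, at any constant rate and for a constant fraction of errors. Corollary~\ref{cor:lcc} starts at this query complexity and gives the optimal decay of the redundancy as $Q$ grows. For comparison, $m$-variate lifted Reed--Solomon codes in characteristic $2$ have $Q\approx N^{1/m}$ and redundancy about $N/Q^{a_m}$, where $a_2\approx0.415$, $a_3\approx0.145$, and $a_m=O(2^{-m})$ \cite{GKS13,HPPVY21}. Using derivatives of order below $s$ saves a factor $s$ in relative redundancy and costs a factor $s^{m-1}$ in queries \cite{LW19,HPPVY21}.

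The codes of Theorem~\ref{thm:batch} are all-symbol batch codes in the sense of \cite{BGNY26}. They therefore give PIR codes \cite{FVY15}, and codes with $t$ disjoint repair groups, of redundancy $\sqrt{nt}\cdot n^{o(1)}$ for all $t<n$. For polynomially large $t$ this improves on lifted multiplicity codes, which give $O(t^{0.585}\sqrt N)$ for $t\le\sqrt N$ over large alphabets \cite{LW19}.

\paragraph{Origins of the method.}
Dvir \cite{Dvi11} showed that if the generator matrix of a locally decodable code is not rigid, that is, if it is a sparse matrix plus a matrix of low rank, then one obtains a locally correctable code of very high rate. Our construction follows this plan. Many structured matrices are now known not to be rigid \cite{AW17,DE19,DL20,Alm21}. In those results, changing $n^\eta$ entries per row lowers the rank by a factor much smaller than $n^\eta$, whereas we need the full factor $n^{\eta-o(1)}$. We obtain it by bounding the \emph{spiky rank}, a parameter introduced and related to rigidity by Hambardzumyan, Myasnikov, Riazanov, Shirley and Shraibman \cite{HMRSS26}.

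That bound, Lemma~\ref{lem:cauchy}, is the new ingredient. Its proof draws on three older ideas. The first is the fast multipole method \cite{GR87}, which was applied to approximate polynomial interpolation in \cite{DGR96}. The second is to lift a finite field computation to a larger ring and reassemble the answer from local information, as Kedlaya and Umans do with the integers \cite{KU11}. The third is the theory of Carlitz's cyclotomic function fields and their units (see \cite{Hay74} and \cite[Chapter 12]{Ros02}). The few facts we need from this theory are classical, and we prove them directly.

\subsection{Preliminaries}

\paragraph{Notation.}
We write $[N]=\{1,\dots,N\}$, and $\one[\cdot]$ is the indicator of a condition. Logarithms have base $2$. We always have $q=p^\ell$, and a \emph{hyperplane} of $\F_q$ is an $\F_p$-subspace of dimension $\ell-1$. Recovery sets express linear dependencies within the generator matrix, so they remain valid when the field is extended. It therefore suffices to construct our codes over $\F_p$.

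\paragraph{Laurent series.}
Let $\LL=\F_p((u))$ be the field of formal series $\alpha=\sum_{j\ge j_0}\alpha_ju^j$ with $\alpha_j\in\F_p$. The \emph{valuation} $v(\alpha)$ is the least $j$ with $\alpha_j\ne0$, the \emph{leading term} is the corresponding $\alpha_ju^j$, and $v(0)=\infty$. The elements of nonnegative valuation form the ring $\F_p[[u]]$. We split $\alpha=\alpha_{\le j}+\alpha_{>j}$ into the terms with exponent at most $j$ and those with exponent greater than $j$.

\paragraph{Spiky matrices.}
A matrix $M$ over $\F_q$, with rows indexed by $z$ and columns by $y$, is \emph{spiky} if
\[
M(z,y)=a(z)\,b(y)\,\one[\rho(z)=\chi(y)],
\]
where $a(z)\in\F_q$, $b(y)\in\F_p$, and $\rho,\chi$ take values in some common set of labels. After its rows and columns are sorted by label, such a matrix is block diagonal with blocks of rank at most one. The \emph{spiky rank} of a matrix is the least number of spiky matrices that sum to it. This is the definition of \cite{HMRSS26}, except that we require the column weights $b(y)$ to lie in the prime field.

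\paragraph{Low-degree extensions.}
Let $G\subseteq\F_q$ have size $d\ge2$. For $y\in G$, let $L_y$ be the polynomial of degree less than $d$ that is $1$ at $y$ and $0$ on the rest of $G$. The \emph{low-degree extension} of a vector $(x_y)_{y\in G^m}$ is
\[
f(z)=\sum_{y\in G^m}\Ext(z,y)\,x_y,\qquad\text{where }\Ext(z,y)=\prod_{i=1}^mL_{y_i}(z_i)\text{ for }z\in\F_q^m.
\]
It has total degree at most $m(d-1)$, and $f(y)=x_y$ on $G^m$. A univariate polynomial of degree at most $q-2$ sums to zero over $\F_q$. Hence, if $m(d-1)\le q-2$,
\begin{equation}\label{eq:line}
f(z)=-\sum_{t\in\F_q\setminus\{0\}}f(z+tw)\qquad\text{for all }z,w\in\F_q^m.
\end{equation}
When $w$ is uniformly random, so is each point $z+tw$. This gives the following standard code, which has small load but low rate.

\begin{lemma}\label{lem:rm}
Let $d\ge2$, $m\ge1$ and $m(d-1)\le q-2$. For all integers $1\le n'\le d^m$ and $K'\ge1$, there is a systematic linear code over $\F_p$ with dimension $n'$, load $1/K'$, and length at most $\ell d\,(q/d)^m\max(n',qK')$.
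\end{lemma}
\begin{proof}
Let $B=\max(n',qK')$. If $B\le d^m$, let $m'$ be least with $d^{m'}\ge B$, and let $g=1$. Otherwise let $m'=m$ and $g=\lceil B/d^m\rceil$. In both cases $1\le m'\le m$, $n'\le d^{m'}$, and $B\le gd^{m'}\le dB$.

Pad the message with zeros to a vector indexed by $G^{m'}$, and let $f$ be its low-degree extension. Write each value $f(z)$, for $z\in\F_q^{m'}$, in an $\F_p$-basis of $\F_q$ that contains $1$, and store $g$ copies of the result. After reordering, this code is systematic. Its length is $g\ell q^{m'}\le\ell d(q/d)^mB$.

The coefficients in \eqref{eq:line} lie in $\F_p$, so the identity holds separately in each of the $\ell$ coordinates. Applying it with a random $w$ in a random copy decodes any symbol with load at most $q/(gq^{m'})\le q/B\le1/K'$.
\end{proof}

\section{Proof of the main results}

\subsection{Sketch of the proof}

We would like to run the decoder \eqref{eq:line} without storing the low-degree extension $f$. Suppose that $\Ext$ has spiky rank $s$. Each spiky summand partitions the message into blocks and attaches a weighted sum to each block, and every value $f(z)$ is a combination of $s$ such block sums. Call a block heavy if a random $z$ uses it with probability more than about $1/K$. There are at most about $sK$ heavy blocks, so we can afford to store their sums with the code of Lemma~\ref{lem:rm}. The sum over any other block is recomputed from the message whenever it is needed. This happens rarely, so the load on each message symbol is small. Theorem~\ref{thm:main} follows as long as $s$, $q$ and $(q/d)^m$ are all $n^{o(1)}$.

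It remains to bound the spiky rank. Up to scaling, the entries of $\Ext$ are products $\prod_i1/(z_i-y_i)$. Over the real numbers, the fast multipole method approximates $1/(z-y)$ by a short sum of spiky matrices. One sorts the pairs $(z,y)$ by the scale of $|z-y|$, and at each scale one truncates a geometric series. We need an exact formula, and $\F_q$ has no notion of scale. So we lift the entries to a ring $\cO$ that maps onto $\F_q$ and has about $q$ embeddings into $\LL$. Each embedding arranges $\F_q$ in a $p$-ary tree of depth $\ell$, which supplies the scales. An element of $\cO$ is determined exactly, and $\F_p$-linearly, by coarse approximations to all of its embeddings. Thus the approximate expansions combine into an exact one.

Each embedding serves all $m$ factors at once. We therefore pay the factor $q$ only once, and each variable costs only a power of $\ell$. This gives $s=q\cdot\ell^{O(m)}$, while $n$ is roughly $q^m$.

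\subsection{Full proof}

We begin with the bound for Kronecker products of Cauchy matrices.

\begin{lemma}\label{lem:cauchy}
Let $\ell$ be a power of $p$, let $q=p^\ell$, and let $H_1,\dots,H_m$ be hyperplanes of $\F_q$. The matrix
\[
M(z,y)=\prod_{i=1}^m\frac1{z_i-y_i},\qquad z\in\prod_{i=1}^m(\F_q\setminus H_i),\quad y\in\prod_{i=1}^mH_i,
\]
has spiky rank at most $q\,(3p\ell)^{2m+1}$.
\end{lemma}

\begin{proof}
Let $\phi(T)=T^p+ST\in\F_p[S,T]$ be the Carlitz polynomial. Define its iterates by $\phi_0(T)=T$ and $\phi_{j+1}(T)=\phi(\phi_j(T))$. Each $\phi_j$ is monic of degree $p^j$ in $T$, is divisible by $T$, and defines an $\F_p$-linear map on every commutative $\F_p[S]$-algebra. We have
\[
\phi_\ell=\phi_{\ell-1}\cdot\Phi,\qquad\text{where }\Phi=(\phi_{\ell-1})^{p-1}+S.
\]
The polynomial $\Phi$ is monic in $T$ of degree $D=q-q/p$. Let
\[
\cO=\F_p[S,T]/(\Phi),
\]
and let $\lambda\in\cO$ be the class of $T$. Then $\phi_\ell(\lambda)=0$. The first claim lets us lift the entries of $M$ to $\cO$.

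\begin{claim}\label{cl:lift}
There are a ring homomorphism $\ev:\cO\to\F_q$, a hyperplane $H$ of $\F_q$, and an $\F_p$-linear map $c\mapsto\lambda_c$ from $\F_q$ to the $\F_p$-span of $\phi_0(\lambda),\dots,\phi_{\ell-1}(\lambda)$, such that:
\begin{enumerate}
\item $\theta=\ev(\lambda)$ is nonzero, and $\ev(\lambda_c)=c$ for all $c\in\F_q$;
\item for every $c\notin H$ there is $\epsilon_c\in\cO$ with $\lambda_c\,\epsilon_c=\lambda$.
\end{enumerate}
\end{claim}
\begin{proof}
When $S=-1$, the polynomial $\phi$ acts on $\F_q$ as $\tau-1$, where $\tau(c)=c^p$. Since $\ell$ is a power of $p$, we have $(\tau-1)^\ell=\tau^\ell-1=0$ on $\F_q$. The map $(\tau-1)^{\ell-1}$ is given by a monic polynomial of degree $q/p$, so it is nonzero at some $\theta\in\F_q$, and necessarily $\theta\neq0$. At $(S,T)=(-1,\theta)$ we have $\phi_\ell=0$ and $\phi_{\ell-1}\ne0$, and hence $\Phi=0$. Evaluation at this point defines $\ev$.

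Let $\theta_j=(\tau-1)^j\theta=\ev(\phi_j(\lambda))$. Since $\theta_{\ell-1}\ne0$ and $\theta_\ell=0$, the elements $\theta_0,\dots,\theta_{\ell-1}$ form an $\F_p$-basis of $\F_q$. For $c=\sum_jc_j\theta_j$ with $c_j\in\F_p$, set $\lambda_c=\sum_jc_j\phi_j(\lambda)$. This gives the first item.

Let $H=\{c:c_0=0\}$. If $c\notin H$, then $\sum_jc_jX^j$ has an inverse $\sum_jc'_jX^j$ in $\F_p[X]/(X^\ell)$. Substitute for $X$ the linear operator $\phi$ on $\cO$, and apply the product to $\lambda$. As $\phi_\ell(\lambda)=0$, we get $\lambda=\sum_jc'_j\phi_j(\lambda_c)$. Every $\phi_j(\lambda_c)$ is a multiple of $\lambda_c$ in $\cO$, which gives the second item.
\end{proof}

The $q$ maps $c\mapsto(\gamma c)_0$, for $\gamma\in\F_q$, are distinct, so they are all the $\F_p$-linear functionals on $\F_q$. Thus $H_i=\gamma_i^{-1}H$ for some $\gamma_i\ne0$. Replacing $(z_i,y_i)$ by $(\gamma_iz_i,\gamma_iy_i)$ changes $M$ only by a scalar factor, so from now on we assume that every $H_i$ equals $H$.

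Next we map $\cO$ into $\LL$. Regard $\F_p[S]$ as a subring of $\LL$ by setting $S=-u^{1-p}$. Every nonzero element of $\F_p[S]$ then has valuation at most $0$. Let $h=(\ell-1)(p-1)$.

\begin{claim}\label{cl:roots}
The polynomial $\phi_\ell$ has $q$ distinct roots in $\LL$. They form an $\F_p$-subspace $\Lambda$ with $\phi(\Lambda)\subseteq\Lambda$. The valuations of the nonzero elements of $\Lambda$ take exactly $\ell$ values, all between $-1$ and $h-1$.
\end{claim}
\begin{proof}
We have $u^p\phi(T)=(uT)^p-uT$. So $\mu_1=u^{-1}$ satisfies $\phi(\mu_1)=0$. Given a nonzero $\mu_i$ with $v(\mu_i)\ge-1$, the element $g=u^p\mu_i$ has positive valuation, and we may define
\[
\mu_{i+1}=-u^{-1}\big(g+g^p+g^{p^2}+\cdots\big).
\]
Then $(u\mu_{i+1})^p-u\mu_{i+1}=g$, which says that $\phi(\mu_{i+1})=\mu_i$. Also $v(\mu_{i+1})=v(\mu_i)+p-1$. Hence $\mu_1,\dots,\mu_\ell$ are roots of $\phi_\ell$ with the distinct valuations $(i-1)(p-1)-1$. Every nontrivial $\F_p$-combination of them has one of these valuations, so their span has $q=\deg\phi_\ell$ elements and is the full set of roots. It is preserved by $\phi$ because $\phi$ commutes with $\phi_\ell$.
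\end{proof}

Since $\Phi$ divides $\phi_\ell$, it has $D$ distinct roots in $\Lambda$. Let $\Omega$ be the set of these roots. None of them is zero, because $\Phi(0)=S$. For each $\mu\in\Omega$, the substitution $T=\mu$ defines a ring homomorphism $\sigma_\mu:\cO\to\LL$. The next claim says that $\ev(\xi)$ can be read off from the terms of nonpositive exponent in the series $\sigma_\mu(\xi)$.

\begin{claim}\label{cl:glue}
There are $\F_p$-linear maps $\psi_\mu:\LL\to\F_q$, for $\mu\in\Omega$, each vanishing on $u\F_p[[u]]$, such that $\ev(\xi)=\sum_{\mu\in\Omega}\psi_\mu(\sigma_\mu(\xi))$ for all $\xi\in\cO$.
\end{claim}
\begin{proof}
Consider the $\F_p$-linear map
\[
\iota:\cO\to\bigoplus_{\mu\in\Omega}\LL/u\F_p[[u]],\qquad\xi\mapsto(\sigma_\mu(\xi))_{\mu\in\Omega}.
\]
We show that $\iota$ is injective. Suppose that every $\sigma_\mu(\xi)$ has positive valuation. The coefficients of $\prod_{\mu}(X-\sigma_\mu(\xi))$ are symmetric polynomials over $\F_p[S]$ in the roots of the monic polynomial $\Phi$, so they lie in $\F_p[S]$. All but the leading coefficient have positive valuation, so they vanish. Hence $\sigma_\mu(\xi)=0$ for every $\mu$. Now $\xi$ is represented by a polynomial of degree less than $D$ in $T$, and this polynomial has $D$ distinct roots in $\LL$. So $\xi=0$.

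Therefore $\ev\circ\,\iota^{-1}$ is a well-defined $\F_p$-linear map on the image of $\iota$. Extend it linearly to the whole direct sum, and let $\psi_\mu$ be the map that it induces on the summand indexed by $\mu$.
\end{proof}

Set $\alpha_\mu(c)=\sigma_\mu(\lambda_c)$. This is an $\F_p$-combination of the elements $\phi_j(\mu)$, so $\alpha_\mu$ is an $\F_p$-linear map from $\F_q$ to $\Lambda$. For $c\notin H$, apply $\ev$ and $\sigma_\mu$ to the identity $\lambda_c\epsilon_c=\lambda$. We find that $\ev(\epsilon_c)=\theta/c$, that $\alpha_\mu(c)\ne0$, and that $\sigma_\mu(\epsilon_c)=\mu/\alpha_\mu(c)$. For a row $z$ and a column $y$ of $M$, every difference $z_i-y_i$ lies outside $H$. So Claim~\ref{cl:glue}, applied to $\xi=\prod_i\epsilon_{z_i-y_i}$, gives
\begin{equation}\label{eq:sum}
M=\theta^{-m}\sum_{\mu\in\Omega}M_\mu,\qquad\text{where }M_\mu(z,y)=\psi_\mu\left(\prod_{i=1}^m\frac{\mu}{\alpha_\mu(z_i)-\alpha_\mu(y_i)}\right).
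\end{equation}
The last claim is the multipole expansion.

\begin{claim}\label{cl:fmm}
Each $M_\mu$ has spiky rank at most $(3p\ell)^{2m+1}$.
\end{claim}
\begin{proof}
Write $\alpha=\alpha_\mu$. The \emph{pattern} of an entry $(z,y)$ is the list of leading terms of the $m$ nonzero elements $\alpha(z_i)-\alpha(y_i)\in\Lambda$. By Claim~\ref{cl:roots}, at most $(p\ell)^m$ patterns occur. Fix one of them, say $(\beta_iu^{j_i})_{i\in[m]}$, with $\beta_i\in\F_p\setminus\{0\}$ and $j_i\le h-1$. An entry $(z,y)$ has this pattern if and only if $\rho(z)=\chi(y)$, where
\[
\rho(z)=\big(\alpha(z_i)_{\le j_i}-\beta_iu^{j_i}\big)_{i\in[m]},\qquad\chi(y)=\big(\alpha(y_i)_{\le j_i}\big)_{i\in[m]}.
\]
For every row $z$ and every column $y$, define
\[
A_i(z)=\beta_i+u^{-j_i}\alpha(z_i)_{>j_i},\qquad B_i(y)=u^{-j_i-1}\alpha(y_i)_{>j_i}.
\]
Then $v(A_i(z))=0$ and $v(B_i(y))\ge0$. For $\kappa\in\mathbb{Z}_{\ge0}^m$ and $\nu\in\mathbb{Z}_{\ge0}$, write $|\kappa|=\sum_i\kappa_i$, let $b_{\kappa,\nu}(y)\in\F_p$ be the coefficient of $u^\nu$ in $\prod_iB_i(y)^{\kappa_i}$, and let
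\[
a_{\kappa,\nu}(z)=\mu^m\,u^{|\kappa|+\nu-\sum_ij_i}\prod_{i=1}^mA_i(z)^{-\kappa_i-1}\in\LL.
\]
If $(z,y)$ has the fixed pattern, then $\alpha(z_i)-\alpha(y_i)=u^{j_i}(A_i(z)-uB_i(y))$. Expanding $m$ geometric series gives
\[
\prod_{i=1}^m\frac{\mu}{\alpha(z_i)-\alpha(y_i)}
=\prod_{i=1}^m\left(\mu\,u^{-j_i}\sum_{\kappa_i\ge0}\frac{u^{\kappa_i}B_i(y)^{\kappa_i}}{A_i(z)^{\kappa_i+1}}\right)
=\sum_{\kappa,\nu}a_{\kappa,\nu}(z)\,b_{\kappa,\nu}(y).
\]
Since $v(\mu)\ge-1$ and $j_i\le h-1$, we have $v(a_{\kappa,\nu}(z))\ge|\kappa|+\nu-mh$. So the series converges, and the terms with $|\kappa|+\nu>mh$ sum to an element of $u\F_p[[u]]$, on which $\psi_\mu$ vanishes. Only finitely many terms remain. By the $\F_p$-linearity of $\psi_\mu$, for all $z$ and $y$,
\[
M_\mu(z,y)\,\one[\rho(z)=\chi(y)]=\sum_{|\kappa|+\nu\le mh}\psi_\mu(a_{\kappa,\nu}(z))\,b_{\kappa,\nu}(y)\,\one[\rho(z)=\chi(y)].
\]
Each summand on the right is spiky, and the number of summands is
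\[
\binom{mh+m+1}{m+1}\le\big(3(h+1)\big)^{m+1}\le(3p\ell)^{m+1}.
\]
Every entry has exactly one pattern, so summing over the patterns proves the claim.
\end{proof}

As $|\Omega|<q$, the lemma follows from \eqref{eq:sum} and Claim~\ref{cl:fmm}.
\end{proof}

We now pass from Cauchy matrices to the low-degree extension.

\begin{lemma}\label{lem:ext}
Let $\ell$ be a power of $p$, let $q=p^\ell$, and let $G$ be a nonzero proper $\F_p$-subspace of $\F_q$. The matrix $\Ext$, with rows $\F_q^m$ and columns $G^m$, has spiky rank at most $q\,(3p\ell)^{3m+1}$.
\end{lemma}
\begin{proof}
Write $G$ as an intersection of at most $\ell$ hyperplanes $H^{(1)},H^{(2)},\dots$. Say that $c\in\F_q$ has \emph{type} $0$ if $c\in G$. Otherwise its type is the least $j$ with $c\notin H^{(j)}$.

Let $y\in G$. If $c\in G$, then $L_y(c)=\one[c=y]$. If $c\notin G$, then
\[
L_y(c)=\prod_{g\in G\setminus\{y\}}\frac{c-g}{y-g}=\frac{P(c)}{c-y},\qquad\text{where }P(c)=\frac{\prod_{g\in G}(c-g)}{\prod_{g\in G\setminus\{0\}}g}.
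\]
Here we used that $G$ is an additive group, so that $P$ does not depend on $y$.

Sort the rows $z$ into at most $(\ell+1)^m$ classes according to the types of $z_1,\dots,z_m$. Fix a class, and let $I$ be its set of coordinates of nonzero type. On this class,
\[
\Ext(z,y)=\prod_{i\in I}P(z_i)\cdot\prod_{i\in I}\frac1{z_i-y_i}\cdot\one[z_i=y_i\text{ for all }i\notin I].
\]
If coordinate $i\in I$ has type $j$, then $z_i\notin H^{(j)}$ and $y_i\in H^{(j)}$. By Lemma~\ref{lem:cauchy}, the middle factor is therefore a sum of at most $q(3p\ell)^{2m+1}$ spiky matrices; this is also true when $I$ is empty. The first factor can be absorbed into their row weights, and the last can be absorbed by lengthening their labels. Set the row weights to zero outside the class, and sum over the classes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $n$ is bounded in terms of $p$, then $K$ copies of the message suffice. So assume that $n$ is large.

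\emph{Parameters.}
Let $\ell$ be the power of $p$ with $\log\Gamma\le\ell<p\log\Gamma$, and let $q=p^\ell$. Let $e$ be least with $p^e\ge\log n$. As $n$ is large, $1\le e\le\ell/2$. Let $G\subset\F_q$ be an $\F_p$-subspace of size $d=p^{\ell-e}\ge\sqrt\Gamma$, and let $m$ be least with $d^m\ge n$. Then $m=O(\sqrt{\log n/\log\log n})$, and in particular $m\le p^e$. Hence $m(d-1)\le q-p^e\le q-2$, so \eqref{eq:line} and Lemma~\ref{lem:rm} apply. Put
\[
s=q\,(3p\ell)^{3m+1},\qquad W=\ell d\,(q/d)^m.
\]
Since $q/d\le p\log n$ and $\ell=O(\log n)$, each of $q$, $s$ and $W$ is at most $\Gamma^{O(1)}$. We construct a code over $\F_p$ with redundancy at most $Wq^2s^2K$.

Let $K'=qsK$ and $n'=sK'$. If $n'>n$, then Lemma~\ref{lem:rm} already gives a code with dimension $n$, load $1/K$, and length at most $W\max(n,qK)\le Wn'$. So assume that $n'\le n$.

\emph{Encoding.}
Identify $[n]$ with a subset of $G^m$, and set $x_y=0$ for the other $y\in G^m$. By Lemma~\ref{lem:ext} we can write
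\[
\Ext(z,y)=\sum_{j=1}^sa_j(z)\,b_j(y)\,\one[\rho_j(z)=\chi_j(y)].
\]
A \emph{block} is a pair $(j,\omega)$, where $j\in[s]$ and $\omega$ is a label of the $j$th summand. Its \emph{members} are the $y\in[n]$ with $\chi_j(y)=\omega$, and its \emph{sum} is
\[
\Sigma_{j,\omega}=\sum_{y\in[n]:\ \chi_j(y)=\omega}b_j(y)\,x_y\in\F_p.
\]
The low-degree extension of $x$ is then
\begin{equation}\label{eq:blocks}
f(z)=\sum_{j=1}^sa_j(z)\,\Sigma_{j,\rho_j(z)}.
\end{equation}
Call $(j,\omega)$ \emph{heavy} if $\Pr[\rho_j(z)=\omega]>1/K'$ for uniformly random $z\in\F_q^m$, and \emph{light} otherwise. For each $j$ fewer than $K'$ blocks are heavy, so there are at most $n'$ heavy blocks. List their sums, pad the list with zeros to length $n'$, and encode it with the code of Lemma~\ref{lem:rm} that has dimension $n'$ and load $1/K'$. We call the result the \emph{parity part}. The codeword is $x$ followed by the parity part. This code is systematic and linear, and its redundancy is at most $W\max(n',qK')\le Wq^2s^2K$.

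\emph{Decoding.}
A position in the parity part is decoded within the parity part, with load at most $1/K'\le1/K$. To decode a message position $y$, choose $w\in\F_q^m$ uniformly at random. By \eqref{eq:line} and \eqref{eq:blocks},
\[
x_y=-\sum_{t\in\F_q\setminus\{0\}}\ \sum_{j=1}^sa_j(y+tw)\,\Sigma_{j,\rho_j(y+tw)}.
\]
Apply to both sides an $\F_p$-linear map $\F_q\to\F_p$ that fixes $1$. Since $x_y$ and the block sums lie in $\F_p$, this expresses $x_y$ as an $\F_p$-linear combination of the same block sums, with coefficients that do not depend on $x$.

For each pair $(t,j)$, we obtain the sum of the block $(j,\rho_j(y+tw))$ as follows. If the block is light, we read all its members. If it is heavy, its sum is a symbol of the parity part, and we run the decoder for that symbol with fresh randomness. The set $R$ of all positions read is a recovery set for $y$.

\emph{Load.}
For any fixed $w$, we run fewer than $qs$ decoders in the parity part, each of load at most $1/K'$. So each parity position lies in $R$ with probability at most $qs/K'=1/K$.

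A message position $y'$, possibly equal to $y$, is read on behalf of $(t,j)$ only if the block $(j,\chi_j(y'))$ is light and $\rho_j(y+tw)=\chi_j(y')$. As $y+tw$ is uniform in $\F_q^m$, this has probability at most $1/K'$. A union bound over $(t,j)$ gives $\Pr[y'\in R]\le qs/K'=1/K$.
\end{proof}

For the two remaining proofs, fix $E=\Gamma^{O(1)}$ with $E\ge1$ such that the code of Theorem~\ref{thm:main} has length $N\le n+KE$ for every $K$. A decoder of load at most $1/K$ has expected size at most $N/K$. So by Markov's inequality,
\begin{equation}\label{eq:markov}
\Pr\big[|R|>2N/K\big]\le1/2.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:batch}]
Take $K=\lceil8E\sqrt{nk}\rceil$. The redundancy is at most $KE=\sqrt{nk}\cdot\Gamma^{O(1)}$. We have $K^2\ge8kn$, and also $K^2\ge8kKE$ because $k\le n$. Averaging these two inequalities gives $K^2\ge4kN$.

Given $i_1,\dots,i_k\in[N]$, we choose recovery sets one at a time, each of size at most $2N/K$. Let $U$ be the union of the sets chosen so far, so that $|U|\le2(k-1)N/K$. If $R$ is drawn from the decoder for the next request, then
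\[
\Pr[R\cap U\ne\emptyset]\le\frac{|U|}{K}<\frac{2kN}{K^2}\le\frac12.
\]
Together with \eqref{eq:markov}, this shows that some recovery set of size at most $2N/K$ avoids $U$, so the process can continue. The final assertion of the theorem follows by comparing with \eqref{eq:lw}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lcc}]
Choose $A$ so that $\Gamma^A\ge5E$, and take $K=\lceil4n/Q\rceil\le5n/Q$. The redundancy is at most $KE\le\Gamma^An/Q\le n$. Hence $N\le2n$ and $2N/K\le Q$. Condition each decoder on the event $|R|\le2N/K$. It then reads at most $Q$ symbols, and by \eqref{eq:markov} its load is at most $2/K\le Q/N$. If at most $N/(3Q)$ symbols are corrupted, then with probability at least $2/3$ it reads none of them, and so it returns the correct symbol.
\end{proof}

\end{document}
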